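\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=2.7cm]{geometry}

\newcounter{paraga}[section]
\newcommand{\paraga}{\medskip\stepcounter{paraga}\noindent{\bf\arabic{paraga}.}\ }
\newtheorem{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\def\A{{\mathbb A}}\def\R{{\mathbb R}}\def\T{{\mathbb T}}\def\Z{{\mathbb Z}}
\def\jB{{\mathscr B}}\def\jD{{\mathscr D}}\def\jH{{\mathscr H}}\def\jK{{\mathscr K}}
\def\jL{{\mathscr L}}\def\jM{{\mathscr M}}\def\jN{{\mathscr N}}\def\jS{{\mathscr S}}
\def\jV{{\mathscr V}}\def\jX{{\mathscr X}}\def\jY{{\mathscr Y}}
\def\eps{\varepsilon}\def\beps{{\boldsymbol\varepsilon}}
\def\e{{\bf e}}\def\vt{\vartheta}\def\ha{\widehat}\def\demi{\tfrac12}
\def\norm#1{\Vert#1\Vert}

\begin{document}

\title{Arnold diffusion outside a set of infinite codimension\\
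for nearly integrable convex systems on $\A^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $h$ be any Tonelli Hamiltonian on $\R^n$, $n\ge3$, and fix an energy $\e>\min h$ and
finitely many open subsets of $\A^n=\T^n\times\R^n$ which meet $\T^n\times h^{-1}(\e)$.
We consider the systems $H=h+f$, where $f$ lies in a Banach space of smooth or of
real-analytic functions. We construct a generalized ball, of positive radius in an open dense
set of directions, in which the perturbations $f$ such that no orbit of $H^{-1}(\e)$ visits all
the open sets form a closed subset of \emph{infinite codimension}.

It follows that for a generic analytic $f$, for every $\delta>0$ and for \emph{every} small
enough $\eps\neq0$, the system $h+\eps f$ has an orbit which is $\delta$-dense in the energy
level $\e$. This proves the diffusion conjecture for each convex integrable part, in all
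dimensions and on a prescribed energy level.
\end{abstract}

\section{The main results}

Let $n\ge3$ and let $(\theta,r)$ be the angle-action coordinates on $\A^n=\T^n\times\R^n$.

\paraga Arnold's diffusion conjecture \cite{A} concerns analytic Hamiltonians $h(r)+\eps f$.
It predicts that, for generic data and every small enough $\eps$, some orbit joins prescribed
neighborhoods of any two unperturbed tori lying over a connected level set of $h$.
Marco \cite{M} proved a weaker form of it for an arbitrary convex $h$. In his theorem $n=3$,
the perturbations are finitely differentiable, and diffusion holds on an open dense subset of a
``generalized ball'', which could omit arbitrarily small values of $\eps$ on every ray.
We remove these three restrictions and keep $h$ arbitrary.

\paraga Fix a large integer $\kappa$ (an absolute constant). Let $h\in C^\kappa(\R^n)$ be a
Tonelli Hamiltonian: its Hessian is positive definite and its growth is superlinear. Fix
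$\e>\min h$, and let $\jM$ be the product of $\T^n$ with a closed ball whose interior contains
$\{h\le\e\}$. A \emph{polynomial} is a real linear combination of the functions
$r^j\cos 2\pi k\cdot\theta$ and $r^j\sin 2\pi k\cdot\theta$.

The perturbations belong to a Banach space $\jX$ of functions defined at least on $\jM$. We assume
that the restriction map $\jX\to C^\kappa(\jM)$ is continuous, that its image contains the
polynomials, and that the elements whose restriction is a polynomial are dense in $\jX$.
Examples are the spaces $C_b^{\kappa'}(\A^n)$, $\kappa\le\kappa'<\infty$, used in \cite{M}, and
the space of real functions which are holomorphic on the product of a complex strip with a
complex ball and continuous up to its boundary.

Let $\jS$ be the unit sphere of $\jX$. The generalized ball attached to a threshold function
$\beps_0:\jS\to[0,+\infty[$ is
$$
\jB(\beps_0)=\{\eps f\mid f\in\jS,\ 0<\eps<\beps_0(f)\}.
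$$

We say that $Z\subset\jX$ is a \emph{graph of codimension $q$} if there are an integer $k$,
a bounded map $\sigma:Z\to\R^k$ (the \emph{labels}), a subspace $\jV\subset\jX$ of dimension
$k+q$ and a constant $c_0$ such that
\begin{equation}\label{eq:graph}
\norm v\le c_0\big(\norm{f'-f-v}+|\sigma(f')-\sigma(f)|\big),\qquad f,f'\in Z,\ v\in\jV .
\end{equation}
Thus $k+q$ coordinates of a point of $Z$ are Lipschitz functions of the other coordinates and of
$k$ parameters. A set has \emph{infinite codimension} if, for each $q$, it is covered by countably
many graphs of codimension $q$. Such a set is meager, has measure zero for every Gaussian measure
of full support (when $\jX$ is separable), and is avoided by a generic translate of any Lipschitz
family with finitely many parameters (Lemma~\ref{lem:codim}).

\paraga Our main result is the following.

\begin{thm}\label{thm:1}
Let $O_1,\dots,O_l$ be open subsets of $\A^n$ which meet $\T^n\times h^{-1}(\e)$. There is a lower
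semicontinuous threshold function $\beps_0$, positive on an open dense subset of $\jS$, with the
following property. The set of all $f\in\jB(\beps_0)$ for which $H=h+f$ has no orbit in
$H^{-1}(\e)$ intersecting every $O_i$ is closed in $\jB(\beps_0)$ and has infinite codimension.
\end{thm}

As in Arnold's formulation, the perturbation may also depend on $\eps$.

\begin{cor}
Let $\varphi:[-1,1]\to\jX$ be Lipschitz, with $\varphi(0)=0$. For $f$ in a residual subset of $\jX$
and for each $\delta>0$, there is $\eps_0>0$ such that, for all $\eps$ with $0<|\eps|<\eps_0$, the
system $h+\eps(f+\varphi(\eps))$ has an orbit which is $\delta$-dense in its energy level $\e$.
\end{cor}

\paraga Results comparable to that of \cite{M} were obtained by Kaloshin and Zhang \cite{KZ} and by
Cheng \cite{C}, following a program of Mather. Diffusion along one resonance in higher dimensions
is proved in \cite{BKZ}. Cheng and Xue \cite{CX} treat all $n\ge3$, for $C^\kappa$ or $C^\infty$
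perturbations and a residual set of values of $\eps$.

The closest result to the Corollary is the recent preprint of Gulkanov \cite{G}. It obtains
diffusion for generic analytic perturbations and all small $\eps$, for $n\geq3$ and without
convexity. There $h$ itself has to be generic (condition (H4) of \cite{G} excludes $\demi|r|^2$),
the orbit visits two neighborhoods, its energy is chosen anew for each $\eps$, and the exceptional
sets are only claimed to be meager. Theorem~\ref{thm:1} removes these limitations in the convex
case. It does not cover nonconvex $h$. We also leave open whether $\beps_0$ can be taken constant,
and we do not estimate the measure of the set of directions where it vanishes.

\paraga The proof has a geometric part and a perturbative part. Both are phrased in terms of the
weak KAM solutions of the equation $H=\e$, whose cohomology classes form a hypersurface $\Sigma$
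close to $h^{-1}(\e)$. Roughly speaking, a class is \emph{admissible} when its Aubry set lies in
finitely many normally hyperbolic cylinders or hyperbolic orbits, and it is \emph{good} when orbits
can pass from it to all nearby classes. The definitions are in Section~\ref{sec:setting}.

\begin{thm}\label{thm:2}
Let $O'_1,\dots,O'_l\subset\R^n$ be open sets which meet $h^{-1}(\e)$. There is a lower
semicontinuous threshold function $\beps_0$, positive on an open dense subset of $\jS$, such that
for each $f\in\jB(\beps_0)$ there is a connected set of admissible classes which contains, for each
$i$, a class whose solutions have their graphs in $\T^n\times O'_i$.
\end{thm}

\begin{thm}\label{thm:3}
For all small $f\in C^\kappa(\jM)$ outside a set of infinite codimension, every admissible class
is good.
\end{thm}

To prove Theorem~\ref{thm:2} we approximate $f$ by a polynomial, and cross its finitely many
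resonances along much weaker ones which we create. This strategy is also that of \cite{G}. Our
treatment of the crossings is different. We add a narrow peak to the potential, away from the
periodic orbits that we follow. These orbits then reach the critical energy without degenerating,
and no singular cylinder appears. The resulting transition from a cylinder to a hyperbolic orbit
is of the type called asymmetric bifurcation in \cite{KZ}.

Theorem~\ref{thm:3} rests on the criterion of total disconnectedness of Cheng and Yan \cite{CY},
combined with the method of pseudographs of Bernard \cite{B}. We compare two nearby systems which
both violate the criterion. The idea of bounding the difference of two exceptional parameters in
this way is due to Gelfreich and Turaev \cite{GT}, who assume transverse homoclinic cylinders. We
need no transversality. Infinite codimension is inherited by dense subspaces, so the analytic case
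requires no further argument.

\paraga Theorem~\ref{thm:3} is proved in Section~\ref{sec:good}. The crossings are studied in
Section~\ref{sec:classical}, and the remaining statements are proved in Section~\ref{sec:proofs}.
The appendix contains what we need about normally hyperbolic cylinders.

\section{The setting}\label{sec:setting}

\subsection{Sets of infinite codimension}

\begin{lemma}\label{lem:codim}
Let $Z\subset\jX$ have infinite codimension.
\begin{enumerate}
\item $Z$ is meager. If $\jX$ is separable, $Z$ is null for each Gaussian measure of full support.
\item The preimage of $Z$ by a continuous linear map with dense image has infinite codimension.
\item Let $a(s)\in\R\setminus\{0\}$ and $\psi(s)\in\jX$ be locally Lipschitz functions on an open
subset of $\R^j$. The set of all $f$ such that $a(s)f+\psi(s)\in Z$ for some $s$ has infinite
codimension.
\end{enumerate}
\end{lemma}

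\begin{proof}
Inequality (\ref{eq:graph}) survives a small displacement of $\jV$, so $\jV$ can be taken in any
dense subspace. This gives 2. Since the labels are bounded, the closure of a graph is a graph.
It meets each translate of $\jV$ in a Lipschitz image of a subset of $\R^k$, which is
Lebesgue-null if $q\ge1$. So the graph is nowhere dense, and it is Gaussian-null by the Fubini
theorem, with $\jV$ in the Cameron--Martin space. For 3, restrict $f$ to a ball and $s$ to a
compact set, and add $s$ to the labels.
\end{proof}

\begin{lemma}\label{lem:criterion}
Let $y\mapsto f_y$ and $y\mapsto\sigma_y$ be continuous maps from a separable metric space $\jY$ to
$C^\kappa(\jM)$ and $\R^k$. Assume that for each $y$ there is a space $\jV$ of dimension $k+q$ which
contains no $v\ne0$ such that
\begin{equation}\label{eq:tangent}
f_{y'_j}-f_{y_j}=\eps_jv+o(\eps_j),\qquad \sigma_{y'_j}-\sigma_{y_j}=o(\eps_j)
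\end{equation}
for some sequences $y_j,y'_j\to y$ and $\eps_j\to0^+$. Then $\{f_y\mid y\in\jY\}$ is covered by
countably many graphs of codimension $q$.
\end{lemma}

\begin{proof}
If (\ref{eq:graph}) failed on every neighborhood of $y$, the compactness of the unit sphere of
$\jV$ would yield such sequences. Countably many of these neighborhoods cover $\jY$.
\end{proof}

\subsection{Solutions and Aubry sets}

Let $f$ be small in $C^\kappa(\jM)$. After cutting $f$ off near $\partial\jM$, the function $H=h+f$
is a Tonelli Hamiltonian. A \emph{solution of class $c\in\R^n$} is a semiconcave function $u$ on
$\T^n$ such that $H(\theta,c+du)=\e$ almost everywhere, that is, a backward weak KAM solution. Its
\emph{graph} is the closure of the set of points $(\theta,c+du(\theta))$. The classes which admit a
solution form the level set $\Sigma=\{\alpha_H=\e\}$ of Mather's function. It is a convex
hypersurface at distance $O(\norm f)$ from $h^{-1}(\e)$.

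For a closed invariant set $Z\subset H^{-1}(\e)$, let $\Sigma(Z)$ be the set of classes of the
solutions whose graph lies in $Z$. The graph of a limit of equi-semiconcave functions lies in the
limit of their graphs, so $\Sigma(Z)$ is closed. We say that $c\in\Sigma$ is \emph{good} if each set
$\Sigma(Z)$ which contains $c$ is a neighborhood of $c$ in $\Sigma$.

Set $d=n-1$. We also use weak KAM theory for a time-periodic Tonelli Hamiltonian $K(x,y,s)$ on
$\A^d$, on the section $s=0$. Given $c\in\R^d$, let $A^i_c(x,x')$ be the minimal action over $i$
periods of the normalized Lagrangian $L-c\cdot\dot x+\alpha(c)$. The solutions are the functions such
that $u=\min_x\big(u(x)+A^1_c(x,\cdot)\big)$. A curve is \emph{calibrated} by $u$ when its action
equals the increment of $u$. We use the following standard facts \cite{B,B2,F}.

\begin{itemize}
\item The $A^i_c$ are equi-semiconcave. The Peierls barrier $B=\liminf A^i_c$ is the uniform limit
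of $\min_{N\le i\le N'}A^i_c$ when $N'\to\infty$ and then $N\to\infty$.
\item The Aubry set $\{B(x,x)=0\}$ lifts to a compact, invariant and chain recurrent graph, whose
orbits are calibrated by every solution. In a finite covering, the Aubry set is the preimage of the
Aubry set.
\item The \emph{static classes} are the classes of the relation $B(a,a')+B(a',a)=0$ on the Aubry set.
Each one has a connected suspension and carries an ergodic minimizing measure. The limit set of a
calibrated half-orbit lies in a static class and carries a minimizing measure.
\item If $a$ ranges over one point of each static class, then
$B(x,x')=\min_a\big(B(x,a)+B(a,x')\big)$, and $u=\min_a\big(u(a)+B(a,\cdot)\big)$ for each
solution $u$.
\end{itemize}

\subsection{Models and admissible classes}

A \emph{classical system} is a Hamiltonian $C=\demi Q(y)+U(x)$ on $\A^d$, with $Q$ a positive
definite quadratic form and $U$ smooth. A \emph{model} is a pair $(C,c^0)$ of one of two types.
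\begin{itemize}
\item[I.] The class $c^0$ is $0$, the potential is independent of $x_d$, and its global maxima on
$\T^{d-1}$ are nondegenerate. The Aubry set is then a finite union of circles of equilibria.
\item[II.] The Aubry set of the class $c^0$ is a finite union of hyperbolic equilibria and of
periodic orbits which are hyperbolic in their energy level.
\end{itemize}
An \emph{$\eta$-perturbation} of the model is a pair $(K,c)$ with $|c-c^0|<\eta$ and, up to a
constant,
$$
K=\nu y_d+C(x,y)+R(x,y,s),\qquad \sup_s\norm{R(\cdot,\cdot,s)}_{C^{\kappa-3}}<\eta,
$$
where $R$ is periodic in $s$ with period less than $\eta$. The number $\nu$ is arbitrary in type I and
zero in type II. In the frame rotating with speed $\nu$ all a priori bounds are uniform. So there is
$\rho$, depending only on the model, such that for small $\eta$ all minimizers of the normalized
action with duration at least $1$ stay in $\{|y|<\rho\}$. For each model we fix $\eta$ so small that
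Lemmas~\ref{lem:local} and~\ref{lem:reduction} below apply on the covering $\R^d/2\Z^d$.

A \emph{chart} consists of unimodular coordinates $\theta=(x,t)\in\T^d\times\T$, a point
$r^0\in h^{-1}(\e)$ whose frequency $\omega=\nabla h(r^0)$ satisfies $\omega_n>0$, a small smooth
function $\chi$ on $\T^n$ and a small scale $\varsigma>0$. We define $K(x,y,s)$, with $s=\varsigma t$,
by solving near $r^0$ the equation
\begin{equation}\label{eq:chart}
H\big(\theta,\ r^0+d\chi(\theta)+(\varsigma y,-\varsigma^2K)\big)=\e .
\end{equation}
The orbits of $K$ are those of $H$ in the corresponding part of $H^{-1}(\e)$. The classes of $\Sigma$
near $r^0$ are parametrized by the first $d$ components of $(c-r^0)/\varsigma$, which we again denote
by $c$.

A class of $\Sigma$ is \emph{admissible} if, in some chart, $(K,c)$ coincides on $\{|y|\le\rho\}$ with
an $\eta$-perturbation of a model. This is an open condition on $(f,c)$. We then replace $K$ by this
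perturbation. Its long minimizers are orbits of $H$, and its solutions yield solutions of $H$. All
solutions of $H$ of this class are obtained in this way. Indeed they form a connected set (consider
$\min(u,u'+b)$, $b\in\R$), in which those whose graph lies in $\{|y|<\rho\}$ form an open and closed
subset.

\section{From admissible classes to good classes}\label{sec:good}

\subsection{Reduction to twist maps}

\begin{lemma}\label{lem:local}
If $\eta$ is small enough, the Aubry set of an $\eta$-perturbation lies in any prescribed
neighborhood in $\A^d$ of the Aubry set of the model.
\end{lemma}

\begin{proof}
Consider $\eta_j$-perturbations with $\eta_j\to0$, with solutions $u_j$, and let $F_j$ be the iterate
of the return map whose duration is closest to $1$. After extraction, $u_j\to u$ and $F_j$ tends to
the time-one map of $C$ composed with a translation in $x_d$, which is trivial in type II. So $u$ is
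fixed by the time-one Lax--Oleinik operator of the model composed with this translation. The two
operators commute, the powers of the translation accumulate on the identity, and the Lax--Oleinik
semigroup of $C$ converges \cite{F}. Hence $u$ is a solution of the model. In type I it is therefore
independent of $x_d$.

Let $S$ be a $C^1$ subsolution of the model which is strict outside its Aubry set \cite{FS}, and
independent of $x_d$ in type I. The function $\Theta=u-S$ takes finitely many values on this Aubry
set, and increases strictly along $u$-calibrated curves outside it. Let $b$ be none of these values.
For some $\delta>0$ and all large $j$, the map $F_j$ sends its Aubry points with
$\Theta\ge b-\delta$ to points with $\Theta\ge b+\delta$. By chain recurrence, it has no Aubry point
with $|\Theta-b|<\delta$. Since the periods tend to $0$, the limit points of the Aubry sets form a
union of $u$-calibrated orbits of $C$, up to translations in $x_d$ in type I. So $\Theta$ is constant
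on each of these orbits, and they lie in the Aubry set of the model.
\end{proof}

The next lemma, proved in the appendix, expresses a solution near its Aubry set by a function of one
variable. Time reversal gives its analogue for forward solutions.

\begin{lemma}\label{lem:reduction}
The components of the Aubry set of a model have arbitrarily small disjoint closed neighborhoods
$\jN\subset\A^d$ with the following property. For $\eta$ small, each $\eta$-perturbation admits an
iterate $F$ of its return map and, for each $\jN$, a generating function $\ell(\vt,\vt')$ of a twist
map, a function $\Psi$ on a fixed open set $\jD\subset\T\times\T^d$, and a function $\vt:W^-\to\T$ on
a local unstable manifold $W^-$, such that:
\begin{enumerate}
\item In the $C^1$ norm, these objects are Lipschitz functions of $c$, of $\alpha(c)$ and of the
restriction of $K$ to $\jN$ (the period, $\nu$ and the order of the iterate being fixed).
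\item If the Aubry set meets $\jN$, the critical value of $\ell$ is $0$ and its minimizing measures
correspond bijectively to those of $F$ in $\jN$. For each solution $u$ there is then a solution
$\ha u$ for $\ell$ such that
\begin{equation}\label{eq:reduction}
u(x)\le\ha u(\vt)+\Psi(\vt,x)\quad\text{on }\jD .
\end{equation}
If a $u$-calibrated half-orbit $(z_i)_{i\le0}$ of $F$ stays close enough to the Aubry set in $\jN$,
then it lies in $W^-$, the sequence $\vt(z_i)$ is $\ha u$-calibrated, and equality holds in
(\ref{eq:reduction}) at $(\vt(z_{-1}),x(z_0))$.
\end{enumerate}
For a hyperbolic equilibrium of the model, the circle $\T$ is replaced by a point.
\end{lemma}

\subsection{A criterion for good classes}

Fix an admissible class and lift $K$ to the covering $\R^d/2\Z^d$. Since $d\ge2$, each component of
the Aubry set of the model has at least two lifts, so $K$ has at least two static classes. Assume that
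they are finite in number, and denote them by $S_1,\dots,S_p$, with $a_i\in S_i$ and
$u_i=B(a_i,\cdot)$. We say that $(i,j)$, $i\ne j$, is \emph{adjacent} if
$B(a_i,a_j)<B(a_i,a_k)+B(a_k,a_j)$ for all $k\ne i,j$. Any two indices are joined by a chain of adjacent
pairs. For an adjacent pair, set
$$
\jH_{ij}=\{x\notin S_i\cup S_j\mid B(a_i,x)+B(x,a_j)=B(a_i,a_j)\}.
$$
This locally compact set is disjoint from the Aubry set and lifts continuously to a set of
$u_i$-calibrated orbits. It is nonempty, since it contains limits of points of long minimizers from
$a_i$ to $a_j$. Along its orbits $B(a_i,x)+B(x,a_i)$ is nondecreasing and $B(a_j,x)+B(x,a_j)$ is
nonincreasing. So these orbits go from $S_i$ to $S_j$, uniformly on compact subsets of $\jH_{ij}$ by
Dini's theorem.

The following lemma is a variant of the Arnold mechanism of \cite[Section 9]{B}.

\begin{lemma}\label{lem:mechanism}
Assume that there are finitely many static classes, and that no set $\jH_{ij}$ contains a continuum
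with more than one point. Then the class $c$ is good.
\end{lemma}

\begin{proof}
Let $Z$ contain the graph of a solution $u$ of class $c$. We use the following observation. Suppose
that $v$ is semiconcave near $x$, that the graph of $c'+dv$ lies in $Z$, and that $x$ is a local
minimum of $v+A^k_{c'}(\cdot,x')$. Then $v$ is differentiable at $x$ and the minimizer starts at
$(x,c'+dv(x))$, so it lies in $Z$.

\smallskip
$\bullet$ Let $(i,j)$ be adjacent, and assume that the graph of $u_i$ over a neighborhood of $S_i$ lies
in $Z$. Choose $x_0\in\jH_{ij}$ in this neighborhood. It has a small compact neighborhood $\Omega$,
disjoint from the Aubry set, whose boundary avoids $\jH_{ij}$. Set
$$
v_j(x')=\min_{N\le k\le N'}\ \min_{x\in\Omega}\
\big[u_i(x)+(c-c')\cdot(x-x_0)+A^k_{c'}(x,x')\big]-B(a_i,a_j).
$$
For suitable $N,N'$ and $c'$ close to $c$, the minimum over $k$ of the bracket is uniformly close to
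$\min_m[u_i(x)+B(x,a_m)+u_m(x')]$. By adjacency, for $x'$ in a small compact neighborhood $\Omega_j$ of
$S_j$, the latter quantity is minimal exactly when $m=j$ and $x\in\jH_{ij}$. So the minima in $v_j$ are
interior to $\Omega$. Therefore $v_j$ is as close as we wish to $u_j$ on $\Omega_j$, and the graph of
$c'+dv_j$ over the interior of $\Omega_j$ lies in $Z$. Taking $c'=c$ and passing to the limit, we see
that the same is true of the graph of $u_j$.

\smallskip
$\bullet$ The relation $u(a_j)=u(a_i)+B(a_i,a_j)$ is a partial order on the indices. If $i$ is minimal,
then $u-u_i$ is constant near $S_i$. Following chains of adjacent pairs, we obtain functions $v_j$ as
above for all $j$.

\smallskip
$\bullet$ The numbers $b_j=\frac1p\sum_mu_m(a_j)$ satisfy $b_m<b_j+B(a_j,a_m)$ for $j\ne m$. Set
$$
v(x')=\min_{N\le k\le N'}\ \min_j\ \min_{x\in\Omega_j}\ \big[b_j+v_j(x)+A^k_{c'}(x,x')\big],
$$
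with new integers $N,N'$. The limit problem is to minimize $b_j+u_j(x)+B(x,a_m)+u_m(x')$. This
quantity is at least $b_m+u_m(x')$, with equality exactly when $j=m$ and $x\in S_j$. So the minima are
again interior when $c'$ is close to $c$, now for all $x'$. Hence the graph of $c'+dv$ lies in $Z$, and
so does the graph of the solution $\liminf_k\min_x[v(x)+A^k_{c'}(x,\cdot)]$. The minimum of its deck
translates is a solution of class $c'$ on the base, with graph in $Z$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:3}}

The set of admissible pairs $(f,c)$ is covered by countably many open sets on which the chart, the
model and the cut-off of $K$ are fixed. We work in one of them. By (\ref{eq:chart}), $K$ is a $C^1$
function of $f$, with values in $C^{\kappa-3}$. Replacing $f$ by $f+\eps v$ decreases the action of an
orbit segment, to first order, by $\eps/\varsigma$ times the integral of $v$ along the corresponding
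orbit of $H$. The class in $\Sigma\subset\R^n$, which encodes both $c$ and $\alpha(c)$, will always be
among the labels. By Lemma~\ref{lem:mechanism}, it is enough to prove the next two lemmas. The first
one is in the spirit of \cite{BC}.

\begin{lemma}\label{lem:measures}
The set of all $f$ for which some admissible class has infinitely many ergodic minimizing measures has
infinite codimension.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:criterion} to the space of all $(f,c,\mu_1,\dots,\mu_{n+q})$, where the $\mu_i$ are
distinct ergodic minimizing measures. Seen on the tangent bundle, a minimizing measure of one system is
closed, so its normalized action for any other system is nonnegative. Apply this to $y_j$ and $y'_j$ in
both orders. If (\ref{eq:tangent}) holds, we find that $v$ has zero mean for each of the invariant
measures of $H$ associated with the $\mu_i$. These measures are linearly independent, and we take for
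$\jV$ the span of a dual family.
\end{proof}

Outside this set there are finitely many ergodic minimizing measures, also on the covering and for the
iterates of the return map. In particular there are finitely many static classes.

\begin{lemma}\label{lem:rigidity}
Among the remaining $f$, those for which some set $\jH_{ij}$ of some admissible class contains a
nontrivial continuum form a set of infinite codimension.
\end{lemma}

\begin{proof}
Write $u^-=B(a_i,\cdot)$ and $u^+=B(\cdot,a_j)$, and lift the continuum to a set $Y$ in the phase space.
Lemma~\ref{lem:reduction} provides $\jN^\pm,\ell^\pm,\Psi^\pm,\ha u^\pm$ at the two ends of the orbits
of $Y$. For large $k$, let $I^\pm_k$ be the arc $\vt(F^{\pm(k+1)}Y)$. We describe the end $-$ and often
omit the sign; the other end is symmetric.

\smallskip\noindent\emph{Step 1. Two kinds of ends.}
Calibrated sequences of a twist map do not cross. So there is a continuous monotone circle map $G$ of
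degree one such that $G(\vt_{-1})=\vt_0$ for each $\ha u$-calibrated pair. We say that the end is
\emph{summable} if $\sum|I_k|<\infty$. In this case the diameter of $F^{-k}Y$ tends to $0$, because two
consecutive angles determine a point of the cylinder and the unstable leaves are contracted. If the end
is summable for a nontrivial subcontinuum, we replace $Y$ by it. We do this at both ends.

Suppose that no nontrivial subcontinuum is summable. Then each of them projects onto a nontrivial arc
for large $k$. This arc contains no wandering point of $G$, since the preimages of a wandering interval
are disjoint. If the rotation number of $G$ were rational, the arc would consist of periodic points and
there would be infinitely many ergodic minimizing measures. So $G$ is semiconjugate to an irrational
rotation. A nontrivial fiber of the semiconjugacy would have a preimage in the arc, containing wandering
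points. Hence $G$ is a minimal homeomorphism, and we say that the end is \emph{minimal}. In this case
$\jN^-$ contains only one static class, so $\jN^-\ne\jN^+$.

\smallskip\noindent\emph{Step 2. The space $\jV$ and the labels.}
Set $p=n+8+q$ and choose $z_0,\dots,z_p\in Y$ which project to distinct orbits of $H$. Let $\jV$ be
spanned by bump functions $v_1,\dots,v_p$, supported away from the Aubry set, such that the integral of
$v_a$ along the orbit of $z_b$ is $\varsigma\delta_{ab}$. If $\jN^-\ne\jN^+$, these orbits leave the
union of the sets $\jN$, and we take the supports outside its projection.

Next choose a rational $\delta>0$, small in terms of $\jV$. Then choose $N$ so large that the orbits of
the $z_a$ meet the supports only between the iterates $F^{-N}$ and $F^N$, and that at each summable end
\begin{equation}\label{eq:tail}
\sum_{k\ge N}|I^\pm_k|<\delta,\qquad \operatorname{diam}F^{\pm N}Y<\delta .
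\end{equation}
For $z\in Y$, set $\vt^\pm(z)=\vt(F^{\pm(N+1)}z)$, and let $\varsigma\,\bar v(z)$ be the integral of
$v\in\jV$ along the orbit from $F^{-N}z$ to $F^Nz$. Thus $\bar v(z_0)=0$, and
$\norm v=\max_a|\bar v(z_a)|$ is a norm on $\jV$. Finally choose nontrivial continua $Y_a\subset Y$
containing $z_a$, on which $\bar v$ varies by at most $\delta\norm v$ for all $v\in\jV$.

We apply Lemma~\ref{lem:criterion} to the space of all data
$(f,c,u^\pm,\ha u^\pm,Y,Y_0,\dots,Y_p)$ obtained in this way, with the uniform and Hausdorff topologies.
We may fix $\jN^\pm$, $N$, $\delta$ and the kinds of the ends, for which there are countably many choices.
The $n+8$ labels are the class, the endpoints of $I^\pm_N$ and the values of $\ha u^\pm$ at these
endpoints (at a minimal end we take zeros instead).

Suppose that (\ref{eq:tangent}) holds with $v\in\jV$, $\norm v=1$. We drop the index $j$, mark the objects
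of the second sequence with a prime, and set
$$
w=\ha u'-\ha u,\qquad \Delta\ell=\ell'-\ell,\qquad \Delta\Psi=\Psi'-\Psi .
$$
In the $C^1$ norm, $\Delta\ell$ and $\Delta\Psi$ are $O(\eps)$, with a constant independent of $\delta$ and
$N$. At a minimal end they are $o(\eps)$, since $v$ vanishes on $\jN$. Moreover
\begin{equation}\label{eq:step}
w(\vt_0)\le w(\vt_{-1})+\Delta\ell(\vt_{-1},\vt_0)
\end{equation}
for a $\ha u$-calibrated pair, and the opposite inequality holds for a $\ha u'$-calibrated pair.

\smallskip\noindent\emph{Step 3. At a summable end, $w=O(\delta\eps)$ on $I_N\cup I'_N$.}
Let $I_N=[\xi_0,\xi_0^*]$, and let $\xi_k,\xi^*_k\in I_{N+k}$ be backward $\ha u$-calibrated sequences
issued from its endpoints. Let $(\zeta_k)$ be a backward $\ha u'$-calibrated sequence issued from an
interior point. As long as $\zeta_k$ stays between $\xi_k$ and $\xi_k^*$, (\ref{eq:tail}) and
(\ref{eq:step}) give
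$$
w(\xi_0)-w(\zeta_0)\le w(\xi_k)-w(\zeta_k)+O(\delta\eps),
$$
and likewise for $\xi^*$. If it stays between them forever, then $w(\xi_k)-w(\zeta_k)\to0$. Otherwise
consider its first exit, say $\xi_k<\zeta_k$ and $\zeta_{k+1}\le\xi_{k+1}$. The twist condition gives the
Aubry inequality
$$
\ell(\xi_{k+1},\zeta_k)+\ell(\zeta_{k+1},\xi_k)\le\ell(\xi_{k+1},\xi_k)+\ell(\zeta_{k+1},\zeta_k).
$$
Bound $\ha u(\zeta_k)$ from above by using the predecessor $\xi_{k+1}$, and $\ha u'(\xi_k)$ by using
$\zeta_{k+1}$. We obtain
$$
w(\xi_k)-w(\zeta_k)\le\Delta\ell(\zeta_{k+1},\xi_k)-\Delta\ell(\zeta_{k+1},\zeta_k)=O(\delta\eps).
$$
In all cases $w\ge\min(w(\xi_0),w(\xi_0^*))-O(\delta\eps)$ on $I_N$. By the choice of the labels, the
endpoints of $I_N$ and $I_N'$ differ by $o(\eps)$, and $w=o(\eps)$ at these points. Since $w$ is uniformly
Lipschitz, $w\ge-O(\delta\eps)$ on both arcs. Exchanging the two sequences gives the upper bound.

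\smallskip\noindent\emph{Step 4. At a minimal end, for all $a,b$ there are $z\in Y_a$ and $z'\in Y'_b$
such that}
$$
w(\vt^-(z))\le\min w+o(\eps),\qquad w(\vt^-(z'))\ge\max w-o(\eps).
$$
Indeed, by (\ref{eq:step}), $w$ stays within $o(\eps)$ of its maximum during any bounded number of steps of
a backward $\ha u$-calibrated sequence issued from a maximum point. The same holds for the minimum, with
$\ha u'$-calibrated sequences. As $j\to\infty$, these sequences accumulate on orbits of the minimal
homeomorphism $G^{-1}$ of the limit system. So they enter any given open arc within a bounded number of
steps. The arcs $\vt^-(Y_a)$ and $\vt^-(Y'_b)$ converge to nontrivial arcs, which proves the claim.

\smallskip\noindent\emph{Step 5. Conclusion.}
Let $m=\min(u^-+u^+)$. For $z\in Y$, the sum of the action from $F^{-N}z$ to $F^Nz$ and of the two terms
$\ha u^\pm+\Psi^\pm$ at its ends is equal to $m$. By (\ref{eq:reduction}), the same sum, computed for the
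same curve and angles but with the primed functions, is at least $m'$. Hence
$$
m'-m\le\sum_\pm\Big[w^\pm(\vt^\pm(z))+\Delta\Psi^\pm\big(\vt^\pm(z),x(F^{\pm N}z)\big)\Big]
-\eps\bar v(z)+o(\eps).
$$
The opposite inequality holds for $z'\in Y'$. We subtract the two. The terms $\Delta\Psi^\pm$ contribute
$O(\delta\eps)$, by (\ref{eq:tail}) at a summable end and by their size at a minimal end. So for
$z\in Y_a$ and $z'\in Y'_b$,
$$
\eps\big(\bar v(z_a)-\bar v(z_b)\big)\le
\sum_\pm\big[w^\pm(\vt^\pm(z))-w^\pm(\vt^\pm(z'))\big]+O(\delta\eps).
$$
A summable end contributes $O(\delta\eps)$ by Step 3. If there are minimal ends, choose $z,z'$ by Step 4
at the one where the oscillation of $w^\pm$ is largest. Their total contribution is then at most
$o(\eps)$. Thus $\bar v(z_a)-\bar v(z_b)\le O(\delta)$ for all $a,b$. For $\delta$ small, this contradicts
$\norm v=1$.
\end{proof}

\section{Classical systems at the crossings}\label{sec:classical}

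To a direction $g\in\Z^d\setminus\{0\}$ we attach the half-line of all $c$ such that
$\nabla Q(c)\in\R_+g$. We say that a classical system $C$ \emph{links} $g$ and $g'$ if there is a path
$c:\R\to\R^d$ such that all the pairs $(C,c(\cdot))$ are models of type II, and whose two ends go to
infinity while their distances to the half-lines of $g$ and $g'$ tend to $0$. This property lifts to
finite coverings.

\begin{prop}\label{prop:link}
Fix $Q$ and consider one of the following situations.
\begin{itemize}
\item[(a)] $U=0$, and $g,g'$ are any two distinct directions.
\item[(b)] $U=U(x_1)$ has a unique and nondegenerate global maximum, and $g'=-g$, where $g$ is a suitable
direction with $g_1\ne0$ which depends only on $Q$.
\end{itemize}
Then there are trigonometric polynomials $V,V_*$ such that the averages of $V$ along $g$ and along $g'$
have nondegenerate global minima on the quotient tori, and such that for each small $\mu>0$ the system
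$\demi Q+U-\mu(V-\varrho V_*)$ links $g$ and $g'$ for all small enough $\varrho>0$.
\end{prop}

Normalize $\max U=0$ and set $P=-U$. In case (b), write the coordinates as
$(x,\zeta)\in\T\times\T^{d-1}$, with $P(0)=0$. The Lagrangian is
\begin{equation}\label{eq:lag}
L=\tfrac m2\dot x^2+P(x)+\demi|\dot\zeta-\beta\dot x|^2+\mu V(x,\zeta)
\end{equation}
for some $m>0$, $\beta\in\R^{d-1}$ and some Euclidean norm. The covering map
$(x,\zeta)\mapsto(x,q\zeta-px)$ replaces $\beta$ by $q\beta-p$ and only rescales the norm. By Dirichlet's
theorem we may therefore assume that the injectivity radius of $\T^{d-1}$ is at least $100|\beta|$. We take
for $g$ the direction $\dot\zeta=0$, $\dot x>0$ of these new coordinates.

In all cases the total potential will have a unique nondegenerate maximum, at a point $o$, with value $E_0$.
It will be enough to bring a path of models from infinity, in the direction $g$, to a class $c$ with
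$\alpha(c)=E_0$. Indeed
$$
L-bc+E_0=b(L-c+E_0)+(1-b)(L+E_0),
$$
and $L+E_0\geq0$ vanishes only at rest at $o$. So for $0\le b<1$ the Aubry set of $bc$ is the hyperbolic
equilibrium $o$. This continues the path to the class $0$, and the direction $g'$ is treated in the same way
or by reversibility.

\subsection{Case (a), and case (b) with $\beta=0$}

In these cases the system $C_0=\demi Q-P$ has, for each $E\ge0$, a multivalued $C^1$ solution $u_E$ of
$C_0=E$, continuous in $E$, whose class lies on the half-line of $g$. For $E>0$ its calibrated curves are the
closed lines of direction $g$. It is linear in case (a), and equal to $\int\sqrt{2m(E+P)}\,dx$ in case (b).

Let $\Gamma_g$ be the closed line of direction $g$ through $0$, and let $V_g$ be the sum of the functions
$\sin^2\pi\langle k,\cdot\rangle$ over a basis of $g^\perp\cap\Z^d$. Set $V_*=V_gV_{g'}$, or $V_*=V_g$ if
$g'=-g$. Choose a point $o^0\notin\Gamma_g\cup\Gamma_{g'}$ where $P=0$, and set
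$$
V=V_*\sum_{i=1}^d\sin^2\pi(x_i-o^0_i),\qquad V_\varrho=V-\varrho V_* ,
$$
where $x_1,\dots,x_d$ are all the coordinates. The average of $V$ along $g$ is $V_g$ times a positive
function, as required. For $\varrho>0$ small, $-P-\mu V_\varrho$ has a unique nondegenerate maximum $o$ near
$o^0$, with $P(o)=0$ and $0<E_0=O(\varrho)$. For each $E>0$ the line $\Gamma_g$ is a periodic orbit. It is
hyperbolic, because the transverse Hessian of $V_\varrho$ along it is nonnegative, and positive definite
except at finitely many points.

Let $\chi$ be a cut-off equal to $1$ near $o^0$ and supported in a small ball, on which we normalize
$u_E(o^0)=0$. On the set $\{0<\chi<1\}$, $V_\varrho$ has a positive lower bound. Choose successively $E_2$,
$b$ and $\varrho$ small, and set
$$
u=u_E-\chi\,(u_E-u_0)\quad(E_0\le E\le E_2),\qquad u=u_E-\tfrac bE\,\chi\,u_E\quad(E> E_2).
$$
On $\{0<\chi<1\}$, the correction changes $C_0$ by less than $\mu V_\varrho$. On $\{\chi=1\}$, the value of the
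full Hamiltonian at $du$ is $-\mu V_\varrho\le E_0$ in the first case, and at most $E-b+E_0<E$ in the second.
So $u$ is a subsolution at energy $E$, which is strict outside $\Gamma_g\cup\Gamma_{g'}$ except at $o$ when
$E=E_0$. The only complete calibrated curve in $\Gamma_g\cup\Gamma_{g'}$ is $\Gamma_g$. Hence the Aubry set is
$\Gamma_g$ for $E>E_0$, and $\Gamma_g\cup\{o\}$ for $E=E_0$. This is the required path.

\subsection{Case (b) with $\beta\ne0$}

Here $V_*=0$. After multiplying $L$ by a constant, we may assume that $|\beta|=1$. On the strip
$|x|\le\demi$ we use the coordinate $z=\zeta-\beta x$, in which the kinetic energy is diagonal. We choose in this
order a small $\lambda_0$, a large $T_0$, a small $\gamma$, and finally $\mu$.

\paraga {\bf The potential.} Let $\psi:\T\to[-1,1]$ be smooth, with $\psi(x)=x$ near $0$, and set
$$
V=V^0(\xi)-\chi(x)V^1(\xi),\qquad \xi=\zeta-\beta\psi(x).
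$$
Here $V^0=|\xi|^2$ for $|\xi|\le10$ and $V^0\ge100$ elsewhere. The cut-off $\chi$ takes values in $[0,1]$, equals
$1$ near $0$ and is supported in $\{|x|<\gamma\}$. The function $V^1\ge0$ is supported in a ball of radius $\gamma$
at distance $50$ from $0$, which we call the \emph{peak}. It is chosen so that $V^0-V^1$ has a unique nondegenerate
minimum, with value $-D=-1/\lambda_0$. Then
\begin{equation}\label{eq:sep}
V(x,\zeta)\ge V(0,z)-c_1P(x),\qquad |x|\le\demi,
\end{equation}
with $c_1$ independent of $\lambda_0$, $T_0$ and $\gamma$.

We replace $V$ by a very close trigonometric polynomial, and subtract from the latter the small term
$\frac1{2\pi}\sin(2\pi x)\,(\partial_x+\beta\cdot\partial_\zeta)V(0,\zeta)$. This preserves (\ref{eq:sep}), with
$c_1+1$ in place of $c_1$, and we redefine $D=-\min V(0,\cdot)$. The other properties of $V$ used below are open,
uniformly in $\mu$, and we check them on the initial function. By (\ref{eq:sep}), for small $\mu$ the total potential
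has a unique nondegenerate maximum $o$, and $E_0=\mu D$.

\paraga {\bf Passages.} A \emph{passage} is a curve in the strip which goes from $x=-\demi$ to $x=\demi$. Let $X_T$ be
the solution of $m\ddot x=P'(x)$ which does so in time $T$, with energy $E_1(T)>0$ and action $A(T)$. Then $A'=-E_1$,
$A''>0$, and $E_1(T)$ decreases exponentially as $T\to\infty$.

Let $T>0$ satisfy $\lambda:=\mu T^2\le\lambda_0$. Consider the passages of duration $\tau T$ from $\zeta$ to $\zeta'$,
where $|\tau-1|\le\demi$ and $|\zeta|,|\zeta'|\le5$. For $\mu=0$ the minimal one has $x=X_{\tau T}$ and $z$ affine. Let
$Tp_T(\tau,\zeta,\zeta')$ be the integral of $V$ along it. We claim that the action (\ref{eq:lag}) has a unique,
nondegenerate minimum $\jL(\tau,\zeta,\zeta')$ in a fixed neighborhood of this curve, and that
\begin{equation}\label{eq:expansion}
T\jL=M_T+\lambda\tilde p,\qquad M_T=TA(\tau T)+\frac{|\zeta'-\zeta-\beta|^2}{2\tau},\qquad
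\norm{\tilde p-p_T}_{C^2}=O(\lambda),
\end{equation}
uniformly in $T$. The peak plays no role here.

For $T\le1$ this is ordinary perturbation theory in the time $t/T$. For $T\ge1$, give the variations
$\phi=(\phi_x,\phi_z)$, which vanish at both ends, the squared norm $\int\dot\phi_x^2+\phi_x^2+|\dot\phi_z|^2$. The
neighborhood is defined by $\norm{\phi_x}_{H^1}$ small and $|\phi_z|\le1$. The unperturbed second variation is uniformly
coercive, since $P''(0)>0$ and $\dot X_T$ is a positive Jacobi field, also for the two limit problems on half-lines as
$T\to\infty$. The $j$-th derivative of $\int V$ with respect to $\phi$ is $O(T^{1+j/2})$. So the action is uniformly convex
on the neighborhood when $\lambda_0$ is small. To vary $\tau$, stretch only the middle third of the time interval, where
$X_T$ is exponentially small; the same bounds then hold for the derivatives in $(\tau,\zeta,\zeta')$. After the substitution
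$\phi=\mu T^{3/2}\tilde\phi$, the increment of the action is $\mu^2T^3$ times a uniformly convex functional whose
derivatives are uniformly bounded on bounded sets. The implicit function theorem gives (\ref{eq:expansion}).

The function $p_T$ extends continuously, in the $C^2$ norm, to $T\in[0,\infty]$, and $p_\infty$ is $\tau$ times the mean of
$|z|^2$ on the segment from $\zeta+\beta/2$ to $\zeta'-\beta/2$. Along the closed unperturbed orbit through $\zeta$ one has
$|\xi-\zeta|\le2$. So $p_T(1,\zeta,\zeta)$ is a positive definite quadratic function of $\zeta$, with a minimum at most $4$ at a
point $\zeta^0_T$, where $|\zeta^0_T|\le2$ and $\zeta^0_\infty=0$. For $T\le T_0$ this is also the unique minimum of the mean of $V$
over all the closed orbits, $\zeta\in\T^{d-1}$, because the peak lowers these means by $O(\gamma)$ at most. For $T=0$ this is the
assertion on the average of $V$ along $g$.

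\paraga {\bf The periodic orbits.} We claim that the Hessian of $\jL$ is positive definite on a ball of fixed radius around
$(1,\zeta^0_T,\zeta^0_T)$. Since both terms of $M_T$ are convex and $\lambda_0$ is small, it suffices by compactness to check, for each
$T\in[0,\infty]$, that the Hessian of $p_T$ is positive definite on the kernel of that of $M_T$; near $T=\infty$ we discard the term
$TA(\tau T)$. For finite $T$, the kernel consists of the translations $\zeta'=\zeta$, and this is clear. For $T=\infty$, it consists of
the variations which keep the velocity of the segment equal to $-\beta$. Denote by $a_0,a_1$ the components along $\beta$ of the ends of
the segment and by $z_\perp$ the orthogonal one. Then
$$
p_\infty=\int_{a_1}^{a_0}(a^2+|z_\perp|^2)\,da,
$$
whose Hessian at $a_0=-a_1=\demi$, $z_\perp=0$ is positive definite.

The minimum point $\zeta_T$ of $\jL(1,\zeta,\zeta)$ in this ball yields a periodic orbit $\Gamma_T$ of period $T$, which depends
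continuously on $T$. Let $E$ be its energy and $v$ its momentum $\dot z$ at $x=\demi$. Define the class $c=c_x\,dx+v\cdot dz$ by requiring
that $\Gamma_T$ have zero action for the Lagrangian
$$
L_c=L-c_x\dot x-v\cdot\dot z+E .
$$
On the ball, the $L_c$-action of the minimal passages is $\jL$ minus its tangent plane at $(1,\zeta_T,\zeta_T)$. So it is nonnegative,
with a unique and nondegenerate zero. In particular the second variation along $\Gamma_T$ is positive definite for every Floquet
multiplier of modulus one, and $\Gamma_T$ is hyperbolic.

Set $\ell_1=A(T)+TE_1(T)=\int_{-1/2}^{1/2}\sqrt{2m(P+E_1)}\,dx$ and
$e_*=(\partial_\tau-\beta\cdot\partial_{\zeta'})\tilde p$, evaluated at $(1,\zeta_T,\zeta_T)$. Differentiating (\ref{eq:expansion}) gives
\begin{equation}\label{eq:class}
Tv=-\beta+O(\lambda),\qquad E=E_1+\demi|v|^2-\mu\big(e_*+O(\lambda)\big),\qquad c_x=\ell_1+\mu T(\tilde p-e_*).
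\end{equation}
As $T\to0$ we get $(c_x,v)=(m,-\beta)/T+O(T)$, so $c$ is asymptotic to the half-line of $g$. For $\lambda=\lambda_0$ we get
$E=\mu\big(\frac1{2\lambda_0}+O(1)\big)<\mu D$. We stop at the first $T$ for which $E=\mu D$. It remains to prove that up to this value
$\alpha(c)=E$ and the Aubry set is $\Gamma_T$, together with $o$ when $E=\mu D$.

Cut a closed curve at its intersections with the section $\{x=\demi\}$. If it meets the section, the pieces are passages, reversed passages,
and arcs which return to the side they came from. We shall prove that every piece, and every closed curve of duration at least $1$ which avoids
the section, has nonnegative $L_c$-action. We shall also prove that this action is close to $0$ only for passages close to $\Gamma_T$, for short
arcs near the section, and, when $E=\mu D$, for curves close to $o$. This implies the claim: an Aubry orbit other than $\Gamma_T$ and $o$ would stay
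in the section, where the action grows at a positive rate.

\paraga {\bf The range $T\le T_0$.} In the time $t/T$, with derivatives denoted by primes, and up to the derivative of a periodic function of $x$,
$$
T^2L_c=L_0+\lambda(V+l),\qquad L_0=\tfrac m2\big(x'-w(x)\big)^2+\demi|z'+\beta|^2 .
$$
Here $w$ has positive lower and upper bounds, $l$ is affine in the velocity with bounded constant coefficients, and $\lambda\le\mu T_0^2$ is as small as
we wish. On the pieces which are not passages, and on the closed curves which avoid the section, $\int L_0$ is at least a constant times the duration,
and dominates the other term.

A passage with action at most $o(\lambda)$ satisfies $\int L_0=O(\lambda)$. So it is close to the closed unperturbed orbit through some $\zeta$, and its
action is at least $\lambda\big(p_T(1,\zeta,\zeta)-p_T(1,\zeta^0_T,\zeta^0_T)-o(1)\big)$. Hence $\zeta$ is close to $\zeta^0_T$, and paragraph~3 applies.

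\paraga {\bf The range $T\ge T_0$.} Let $\delta$ denote quantities which are as small as we wish when $\lambda_0$ is small and $T_0$ is large. From the formula
for $p_\infty$, $\tilde p$ and $e_*$ are within $\delta$ of $\frac1{12}$ and $\frac14$.

Set $E_1^*=\min(E_1,E-\mu D)\ge0$. By (\ref{eq:class}), it differs from $E_1$ only when $T$ is of order $\mu^{-1/2}$, and then both are exponentially small. Set
$b=Tv$ and $e=(E_1^*+\demi|v|^2-E)/\mu$, so that $|e-\frac14|\le\delta$. By (\ref{eq:sep}),
\begin{equation}\label{eq:split}
L_c\ge\Big[\tfrac m2\dot x^2+(1-c_1\mu)P+E_1^*-c_x\dot x\Big]+\mu\jK,\qquad
\jK=\frac{|z'-b|^2}{2\lambda}+V(0,z)-e,
\end{equation}
where $z'=T\dot z$. Call \emph{cost} the integral of $\jK$ in the time $t/T$. We claim that:
\begin{itemize}
\item every curve $z$ has cost at least $-\frac16-\delta$;
\item if its cost is at most $-\frac16+\delta$, it is close to the segment from $\beta/2$ to $-\beta/2$ run through in time $1$;
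\item if its cost is at most $1$, the ends of its lift are at distance at most $20$.
\end{itemize}

Consider first a curve with nonpositive cost which stays in $\{|z|\le10\}$. The mean of $|z'-b|^2$ on it is $O(\lambda)$. So its duration is bounded and it is close
to a segment with velocity $-\beta$. On such segments $\int(|z|^2-\frac14)\ge-\frac16$, with equality only for the segment above. So the claims hold for curves in
this ball.

Outside $\{|z|<5\}$ and the peak, $\jK\ge10|z'|$. In particular each crossing of the shell $\{5\le|z|\le10\}$ costs at least $50$. So a curve which avoids the peak either
costs at least $49$, or stays in $\{|z|\le10\}$, or costs at least ten times its length.

Finally, the inequality $E-E_1^*\ge\mu D$ means that $D':=2(D+e)/|b|^2$ is at most $1/\lambda$. Therefore, everywhere,
$$
\jK\ge\tfrac{D'}2\big(|z'-b|^2-|b|^2\big)\ge-D'\,b\cdot z'.
$$
So the part of a lifted curve between its first entry in a lift of the peak and its last exit from that lift costs at least $-2D'|b|\gamma\ge-\frac1{100}$. Remove these parts
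successively. An arc which joins two lifts of the peak costs at least $49$. So a curve which meets the peak and has cost at most $1$ has only one such part. Its cost is then at
least $-\frac1{100}$, and its ends are at distance at most $1$. This proves the three claims.

The term $\mu\jK$ in (\ref{eq:split}) contributes $\mu T$ times the cost, hence at least $-\mu T/5$, which tends to $0$ with $\mu$. On a reversed passage, or on a returning arc which
reaches $|x|\le\frac14$, the bracket contributes at least a positive constant. On the other returning arcs $P$ is bounded below, and $\mu\jK\ge-\mu(D+1)$. A closed curve which avoids
the section has cost greater than $1$ if it is not contractible. If it is contractible, its action is $\int(L+E)$, which is small only near $o$ when $E=\mu D$.

On a passage, the integral of the bracket is at least $\ell_1-c_x-O(\mu)$, which is at least $\mu T(\frac16-\delta)$ by (\ref{eq:class}). So a passage with action at most $\delta\mu T$
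has cost at most $-\frac16+\delta$. Its component $z$ is then close to the segment, and $(\tau,\zeta,\zeta')$ is close to $(1,0,0)$. Its component $x$ minimizes the pendulum action up to
$O(\mu T)=o(1)$. It is therefore close to $X_{\tau T}$ in $H^1$, by the compactness of minimizing sequences for this problem and for its two limits on half-lines. So paragraph~3 applies, and
Proposition~\ref{prop:link} is proved. \qed

\section{Proofs of Theorem~\ref{thm:2} and Theorem~\ref{thm:1}}\label{sec:proofs}

\subsection{Paths of admissible classes: proof of Theorem~\ref{thm:2}}

Let $f_0\in\jX$ be a polynomial on $\jM$. It suffices to find $f_1$ arbitrarily close to $f_0$, a neighborhood of $f_1$, and $\eps_1>0$, such that the conclusion holds for $\eps f$ when $f$ lies
in this neighborhood and $0<\eps<\eps_1$. Indeed, we then define $\beps_0(f)$, for $f\in\jS$, as the supremum of the numbers in $[0,1]$ which are valid thresholds on some neighborhood of $f$ in $\jS$.

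\paraga {\bf The broken line.} The direction of the frequency identifies $h^{-1}(\e)$ with the sphere $S^{n-1}$. The nonzero harmonics $k$ of $f_0$ define finitely many great spheres $k^\perp$, the
\emph{walls}. At a rational point $r^0$ we use coordinates in which $\omega=(0,\dots,0,\omega_n)$. Let $Q$ be the restriction of $h''(r^0)/\omega_n$ to the tangent space, and let $U(x)$ be the average in $t$
of $f_0(\cdot,r^0)/\omega_n$. If $r^0$ lies on no wall, $U$ is constant. If it lies on exactly one, we can arrange that $U=U(x_1)$. An arc of a rational great circle issued from $r^0$ is tangent to the half-line of
some $g\in\Z^d$, and every $g$ is obtained in this way.

Take an embedded arc which meets all the sets $O'_i$ outside the walls, is transverse to the walls and avoids their intersections. Move its crossing points to rational points. Near each of them, replace the arc by a short
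great arc with the transverse direction $\pm g$ of Proposition~\ref{prop:link}(b). Approximate the rest by a broken line. We obtain a simple broken line through all the $O'_i$, whose edges are short great arcs with rational
endpoints. We count the crossing points among its vertices. After adding a small polynomial with the same walls to $f_0$, we may assume that at each crossing point $U$ has a unique nondegenerate global maximum. So
Proposition~\ref{prop:link} provides $V$ and $V_*$ at each interior vertex.

\paraga {\bf The perturbation.} Each edge has a resonance lattice $\Lambda$ of rank $n-2$. Along it we use coordinates in which $\Lambda$ corresponds to $x_1,\dots,x_{d-1}$ and $\omega_n>0$. The functions on $\T^{d-1}$ whose global
maxima are nondegenerate form an open set. It is path connected: make one maximum dominant, translate it to $0$, and take convex combinations. Using a partition of unity in $r$, we thus find a trigonometric polynomial
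$W_0(\theta,r)$ with smooth coefficients such that:
\begin{itemize}
\item $W_0(\cdot,r^0)=-\omega_nV$ at each interior vertex;
\item along each edge, the part $[W_0]_\Lambda$ with harmonics in $\Lambda$ has nondegenerate global maxima, and every other harmonic of $W_0$ is resonant at one end of the edge.
\end{itemize}
The pairs $(\demi Q+[W_0]_\Lambda(\cdot,r^0)/\omega_n,\,0)$, where $r^0$ runs over the edges, form a compact family of models of type I. By compactness there are $\eta_1$ and $\rho_1$ with the following property: if in some chart
$K-\nu y_d$ is, up to a constant, $\eta_1$-close on $\{|y|\le\rho_1\}$ to one of these systems and has period less than $\eta_1$, then the classes with $|c|<\eta_1$ are admissible.

Choose a polynomial $W$, close to $W_0$ in $C^\kappa(\jM)$ in terms of $\eta_1$, and equal to $W_0$ over the vertices. Choose a polynomial $W_*$ equal to $\omega_nV_*$ over the interior vertices. Then fix $\mu$ and $\varrho$ small as in
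Proposition~\ref{prop:link}, and set
$$
f_1=f_0+\mu(W+\varrho W_*).
$$
This is as close to $f_0$ in $\jX$ as we wish. Let $f$ be close to $f_1$, and $H=h+\eps f$.

\paraga {\bf The edges.} Let $r^0$ be a point of an edge, at distance at least $R_0\sqrt\eps$ from its ends. On the edge, the divisors $k\cdot\omega$ of the harmonics $k\notin\Lambda$ of $f_0+\mu W_0$ vanish only at the ends, and to first order. So we
can choose $\chi$ such that $-\omega\cdot d\chi/\eps$ is the sum of these harmonics at $r^0$, and then $\chi=O(\sqrt\eps/R_0)$ with all its derivatives. Take $\varsigma=\sqrt{\eps\mu}$. The Taylor expansion of (\ref{eq:chart}) gives, up to a constant and on
$\{|y|\le\rho_1\}$,
$$
K=\frac{\omega_d}{\varsigma\omega_n}\,y_d+\demi Q(y)+\frac{[W_0]_\Lambda(x,r^0)}{\omega_n}
+\frac{(f-f_0-\mu W_0)(\theta,r^0)}{\mu\,\omega_n}+O\Big(\sqrt\eps+\frac1{R_0}\Big)
$$
in the $C^{\kappa-3}$ norm in $(x,y)$. The fourth term is smaller than $\eta_1/2$, by the choice of $W$, $\varrho$ and $f$. We fix $R_0$ large, and take $\eps$ small. Then every class of $\Sigma$ at distance less than $c_2\sqrt\eps$ from such a point $r^0$ is
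admissible, where $c_2>0$ is independent of $\eps$. The graphs of its solutions lie within $O(\sqrt\eps)$ of $\T^n\times\{r^0\}$.

\paraga {\bf The vertices.} At an interior vertex $r^0$, take $\varsigma=\sqrt\eps$, and let $\chi=O(\eps)$ remove the nonresonant harmonics of $f_1(\cdot,r^0)$. On bounded sets and up to a constant,
$$
K=\demi Q(y)+U-\mu(V-\varrho V_*)+O\big(\sqrt\eps+\norm{f-f_1}\big).
$$
This classical system links the directions of the two edges, which converge in the variable $y$ to the corresponding half-lines as $\eps\to0$. Choose a compact part of the linking path so long that, for small $\eps$, its two ends are among the classes obtained in
paragraph~3; recall that $\Sigma$ is at distance $O(\eps)$ from $h^{-1}(\e)$. By compactness, all the classes of this part are admissible when $\eps$ and $\norm{f-f_1}$ are small. The edges and the vertices together give the required connected set. \qed

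\subsection{Proof of Theorem~\ref{thm:1} and of the Corollary}

Each $O_i$ meets an unperturbed torus of energy $\e$ on which the flow is minimal. So there is an open set $O'_i\subset\R^n$ which meets $h^{-1}(\e)$ and such that, for $f$ small, every orbit which meets $\T^n\times O'_i$ meets $O_i$. Take the threshold given by
Theorem~\ref{thm:2} for these sets, truncated by a small constant. By Theorem~\ref{thm:3} and Lemma~\ref{lem:codim}, for $f\in\jB(\beps_0)$ outside a set of infinite codimension, the connected set $\Sigma_0$ of Theorem~\ref{thm:2} consists of good classes. For each closed invariant
set $Z$, the intersection $\Sigma(Z)\cap\Sigma_0$ is then open and closed in $\Sigma_0$, so it is empty or equal to $\Sigma_0$.

Let $\Omega_i$ be the set of points of $H^{-1}(\e)$ whose orbit meets $\T^n\times O'_1,\dots,\T^n\times O'_i$, with $\Omega_0=H^{-1}(\e)$. These sets are open and invariant. Suppose that $\Sigma_0\subset\Sigma(\overline{\Omega_{i-1}})$, which is true for $i=1$. Then
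$\overline{\Omega_{i-1}}$ contains a graph which lies in the open set $\T^n\times O'_i$ and whose class is in $\Sigma_0$. This graph lies in $\overline{\Omega_i}$, so $\Sigma_0\subset\Sigma(\overline{\Omega_i})$. By induction $\Omega_l$ is nonempty, which gives the required orbit. The existence of
such an orbit is an open condition on $f$, so Theorem~\ref{thm:1} is proved.

For the Corollary, apply Theorem~\ref{thm:1} to a finite covering of $\T^n\times h^{-1}(\e)$ by balls of radius $\delta/3$. For $f$ in an open dense subset of $\jX$, the threshold is positive at $\pm f/\norm f$, so $\eps(f+\varphi(\eps))\in\jB(\beps_0)$ for all small $\eps\ne0$. By
Lemma~\ref{lem:codim}, for $f$ outside a meager set none of these perturbations is exceptional. It remains to intersect over $\delta=1/j$, $j\ge1$. \qed

\appendix

\section{Normal hyperbolicity and generating functions}

We prove Lemma~\ref{lem:reduction} for a component $\Gamma$ of the Aubry set of the model which is a circle. For a hyperbolic equilibrium the argument is the same, without the variables $(\vt,J)$.

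\paraga {\bf The model.} The circle $\Gamma$ is the circle $J=0$ of a normally hyperbolic symplectic cylinder with angle-action coordinates $(\vt,J)$, on which $(y-c^0)\,dx-J\,d\vt$ is exact and $C=k(J)$. Moreover $k''>0$. This is immediate in type I. In type II, the cylinder is formed by the
continuations $\Gamma_E$ of the periodic orbit, which are nondegenerate local minimizers of the Jacobi length $\int\sqrt{2(E-U)}\,|dx|$. The length of a fixed curve has a negative second derivative in $E$, hence so does the minimal length. The derivative of the minimal length is the period, so $k''>0$.

Since $\Gamma$ is hyperbolic and has no conjugate points, its unstable manifold is transverse to the fibers \cite{CI}. Extend $\vt$ and $J$ to the local unstable manifold $W^-$ of the cylinder as constants along the unstable leaves. Then $(x,J)$ are coordinates on $W^-$ near $\Gamma$. Fix $T$ so large that
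$\vt-Tk'(J)$ has a negative derivative in $J$, at fixed $x$, along $\Gamma$.

\paraga {\bf Persistence.} Choose a narrow cylinder inside $\jN$. Multiply $R$ by a fixed cut-off which is supported in $\jN$, vanishes near the boundary of the cylinder and equals $1$ near $\Gamma$. Let $F$ be the iterate of the return map whose duration is closest to $T$. It is close to the time-$T$ map of the model
composed with a translation in $x_d$, and these maps form a compact family.

We use the persistence theorem in the following form \cite{HPS,DLS}. The Lyapunov exponents along the unperturbed cylinder vanish. So, for $\kappa$ large and $\eta$ small, the cylinder, its local invariant manifolds and their projections along the leaves persist, are $C^4$-close to the unperturbed ones, and depend in a $C^4$
way on parameters. An orbit which stays near the cylinder in the past lies in $W^-$. The cylinder is symplectic, and the restriction of the symplectic form to $W^-$ is the pull-back of its restriction to the cylinder. Applied to the segment joining two perturbations, the dependence on parameters gives assertion~1 for all the
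objects constructed below.

Let $\varpi=(y-c)\,dx$. Choose coordinates $(\vt,J)$ on the perturbed cylinder, close to the previous ones, such that $\varpi-J\,d\vt$ is exact, and extend them along the leaves. Then $\varpi=J\,d\vt+d\sigma$ on $W^-$ for some function $\sigma$. For $z\in W^-$, the normalized action of the orbit from $z_{-1}=F^{-1}z$ to $z$ is therefore
\begin{equation}\label{eq:action}
\ell\big(\vt(z_{-1}),\vt(z)\big)+\sigma(z)-\sigma(z_{-1}),
\end{equation}
where $\ell$ generates the restriction of $F$ to the cylinder. We extend $\ell$ to the generating function of a nearly integrable twist map of $\T\times\R$. Its long minimizers and the graphs of its solutions are close to $J=0$, where the cut-off is inactive.

By the choice of $T$, the pair $(\vt(z_{-1}),x(z))$ is a system of coordinates on $W^-$ near $\Gamma$. In these coordinates we set
$$
\Psi=\ell\big(\vt(z_{-1}),\vt(z)\big)+\sigma(z),\qquad\text{so that}\qquad \partial_\vt\Psi=-J(z_{-1}).
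$$
This derivative increases with $\vt$. We take for $\jD$ a fixed tube whose slices $x=\mathrm{const}$ are intervals, at whose two ends $\partial_\vt\Psi$ has opposite signs and is bounded away from $0$.

\paraga {\bf Proof of assertion 2.} By (\ref{eq:action}), an invariant measure on the cylinder near $J=0$ has the same mean action for $\ell$ and for $F$. This action is nonnegative, and it vanishes for the minimizing measures in $\jN$. This gives the statement on the measures.

Let $z,z'$ lie in the supports of these measures. The Peierls barrier of $\ell$ from $\vt(z)$ to $\vt(z')$ is a limit of actions of orbit segments whose ends converge to $z$ and $z'$. By (\ref{eq:action}), it bounds the increment of $u\circ x-\sigma$ from $z$ to $z'$. Hence there is a solution $\ha u$ for $\ell$ such that the function
$$
\Delta=\ha u\circ\vt+\sigma-u\circ x
$$
on $W^-$ vanishes on these supports. Again by (\ref{eq:action}), $\Delta$ is nonincreasing along an orbit which is $u$-calibrated, and nondecreasing along an orbit whose angles are $\ha u$-calibrated. In both cases the backward orbit accumulates on the support of a minimizing measure. So $\Delta\le0$ in the first case and $\Delta\ge0$ in the second. Moreover
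\begin{equation}\label{eq:last}
\ha u(\vt(z_{-1}))+\Psi\big(\vt(z_{-1}),x(z)\big)-u(x(z))\ge\Delta(z_{-1}),
\end{equation}
with equality when the orbit from $z_{-1}$ to $z$ is $u$-calibrated.

Since the Lipschitz constant of $\ha u$ is small, the minimum of $\ha u+\Psi(\cdot,x)$ on a slice of $\jD$ is interior. At this minimum $J(z_{-1})$ is the derivative of $\ha u$, so the angles of the backward orbit of $z_{-1}$ are $\ha u$-calibrated. Thus $\Delta(z_{-1})\ge0$, and (\ref{eq:last}) gives (\ref{eq:reduction}).

Along a $u$-calibrated half-orbit, (\ref{eq:last}) is an equality whose left side is nonnegative and whose right side is nonpositive. So both vanish, and by (\ref{eq:action}) the angles are $\ha u$-calibrated. \qed

\end{document}
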